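# Narrow ends, compact fibers, and complex hyperbolic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that a complete complex hyperbolic manifold of complex dimension $n\ge 2$ covers a compact orbifold if one of its ends has bounded geometry and is quasi-isometric to a ray. For $n\ge 3$ we prove the same for every manifold with bounded geometry and at least three ends. In particular, the aperiodic degenerate ends of bounded geometry which occur in hyperbolic $3$-manifolds have no complex hyperbolic counterpart. The proofs use Hodge theory to obtain local rigidity in infinite volume, and then build a lattice out of this rigidity.

## 1. Introduction

One wants to know which discrete groups occur in a given deformation space. For surface groups acting on real hyperbolic $3$-space, the boundary of quasifuchsian space contains groups with accidental parabolics and also *degenerate* groups. The degenerate ends form a continuum, indexed by ending laminations.

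The complex hyperbolic theory is less complete. Schwartz [S] settled the Goldman–Parker conjecture by showing that the interval of discretely embedded ideal triangle groups in $\mathrm{PU}(2,1)$ terminates at an accidental parabolic. This paper concerns the other phenomenon, the degenerate ends.

**1.1. The covering problem.** Let $\mathbf B$ be complex hyperbolic $n$-space and let $G=\mathrm{PU}(n,1)$. We always take $n\ge2$. A *complex hyperbolic manifold* is a quotient $M=\Gamma\backslash\mathbf B$, where $\Gamma\subset G$ is discrete and torsion free. We do not assume that $\Gamma$ is finitely generated. Say that $M$ is *thick* if its injectivity radius has a positive lower bound.

A *narrow end* of $M$ is an unbounded component of the complement of a compact set, on which the injectivity radius has a positive lower bound, and which lies in a bounded neighborhood of a minimizing ray.

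Real hyperbolic geometry has two rich sources of narrow ends. One is the degenerate ends of bounded geometry in dimension $3$. The other, available in all dimensions, is the infinite chains made from Gromov–Piatetski-Shapiro blocks. The authors of [ABB] use both sources to construct invariant random subgroups which are not induced from lattices, and they ask what happens in $\mathrm{SU}(n,1)$.

In complex hyperbolic geometry the evident examples come from lattices. Infinite cyclic covers of compact manifolds have narrow ends, and exist in all dimensions [Kaz]. Compact manifolds which fiber over hyperbolic curves, such as the threefold in [D], have covers with infinitely many ends. We ask whether there are examples which do not come from lattices.

**1.2. Results and methods.** Here is our answer.

**Main Theorem.** *A complex hyperbolic manifold $M$ covers a compact complex hyperbolic orbifold in each of the following cases.*

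1. *$M$ has a narrow end.*
2. *$n\ge3$, $M$ is thick, and $M$ has at least three ends.*
3. *$n\ge 3$, $M$ is thick, $M$ has two ends, and $\pi_1M$ is not finitely generated.*

We deduce this from two more precise results. An *$(\varepsilon,D)$-tube of radius $L$* in $M$ is a minimizing geodesic $\ell:[-L,L]\to M$ such that every point within $L$ of $\ell(0)$ has injectivity radius at least $\varepsilon$ and lies within $D$ of $\ell$.

**Tube Theorem.** *Given $n,\varepsilon,D$, there are a number $L$ and finitely many compact complex hyperbolic orbifolds such that every complex hyperbolic $n$-manifold containing an $(\varepsilon,D)$-tube of radius $L$ covers one of them.*

Nothing is assumed about the manifold away from the tube. For instance, the closed manifolds containing such a tube fall into finitely many commensurability classes.

**Fibration Theorem.** *Suppose that $M=\Gamma\backslash \mathbf B$ has a proper holomorphic map, with connected fibers, onto a complex manifold $Y$ with $1\le\dim Y\le n-2$. Let $N\subset\Gamma$ be the image of the fundamental group of a regular fiber. Then the normalizer of $N$ in $G$ is a lattice containing $\Gamma$. This lattice is cocompact if $M$ is thick. For fixed $n$, only finitely many conjugacy classes of lattices arise from fibers of bounded volume.*

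Both proofs begin with a vanishing theorem for cohomology with coefficients in the Lie algebra $\mathfrak g$ of $G$. On a manifold shaped like a line, Weil's estimate kills cocycles of slow growth. In dimension $3$ the cocycles of faster exponential growth survive. In the complex case, a rescaling of the Hodge decomposition turns any exponential rate into a slow one, and so nothing survives. For fibrations, the vanishing comes from Hodge symmetry on a single fiber.

To pass from rigidity to a lattice, we use geometric limits in the first case and the Hilbert scheme of the fiber in the second.

Among thick manifolds with several ends, two cases remain open when there are no long tubes. These are the case $n=2$, and the case of two ends and finitely generated fundamental group. Note also that narrowness is a condition on $M$, and not merely on its convex core.

**1.3. Overview.** Section 2 collects the results we quote.

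In Section 3 we describe the manifolds which arise as limits of long tubes. In Section 4 we show that they are infinitesimally rigid. In Section 5 we prove the Tube Theorem and Statement 1 of the Main Theorem.

In Section 6 we show that fibers are infinitesimally rigid. In Section 7 we prove the Fibration Theorem and Statements 2 and 3.

*Suggested reading.* Sections 6 and 7 are independent of Sections 3–5. Everything about $\mathrm{PU}(2,1)$ is finished by the end of Section 5. The two central computations are Lemmas 4.2 and 6.1.

**1.4. Related results.** The closest earlier work is the structure theory of Kähler manifolds with several ends, due to Gromov [Gr], Li [L], Napier–Ramachandran [NR1], [NR2], and Delzant–Gromov [DG]. That theory produces a proper map to a Riemann surface. We use it, and go on to produce a compact quotient. For fibrations of manifolds already known to have finite volume, see [KoM] and the survey [Kap].

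The rescaling in Section 4 is a form of Simpson's $\mathbf C^*$-action [Si]. It has been used in a similar way for compact Kähler manifolds, as in [A]. Klingler [Kl] uses Hodge types to prove local rigidity theorems for lattices. Lemma 7.2 is due to Griffiths [Gri, §9]. We include the proof because our monodromy need not be integral.

The Tube Theorem may be compared with the covering theorem of Thurston and Canary [C], and with the finiteness theorem in [BS].

## 2. Background

**2.1. The ball.** Let $\omega$ be the Kähler form of $\mathbf B$, and let $o\in\mathbf B$ be a base point. Convex functions on $\mathbf B$ are plurisubharmonic. Busemann functions are strictly plurisubharmonic. The squared distance to a complete totally geodesic submanifold is strictly plurisubharmonic off that submanifold.

A discrete subgroup of $G$ whose limit set is the whole sphere is Zariski dense. Each of its infinite normal subgroups has the same limit set, and therefore has trivial centralizer in $G$.

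**2.2. Geometric limits.** We write $\Gamma_k\to\Gamma$ for convergence in the Chabauty topology, which is compact and metrizable. Suppose that $\Gamma$ is discrete. Since $G$ has no small subgroups, a sequence $\gamma_k\in\Gamma_k$ converging to $1$ is eventually equal to $1$. Hence any relation among elements of $\Gamma$ eventually holds among their approximants in $\Gamma_k$.

**Lemma 2.1 (the capture lemma).** *Suppose that $\Gamma_k\to\Gamma$ and that $\Gamma$ is discrete. Let $H\subset\Gamma$ be finitely generated, with $H^1(H,\mathfrak g)=0$. Then there are $g_k\to1$ such that $H\subset g_k\Gamma_kg_k^{-1}$ for large $k$.*

*Proof.* By the Hilbert basis theorem, finitely many relations of $H$ suffice to define $\mathrm{Hom}(H,G)$. Thus, for large $k$, approximants of the generators define homomorphisms $H\to\Gamma_k$ converging to the inclusion. By Weil's theorem [W2], the vanishing of $H^1$ implies that these are conjugate to the inclusion by elements tending to $1$. ∎

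**2.3. The adjoint bundle.** Let $E$ be the flat bundle over $M$ with fiber $\mathfrak g\otimes\mathbf C=\mathfrak{sl}_{n+1}(\mathbf C)$. A point $x\in\mathbf B$ is a negative line in $\mathbf C^{n,1}$. It determines a norm $|\cdot|_x$ on the fiber, and a splitting
$$E=E^{-1}\oplus E^0\oplus E^1;\qquad E^{-1}=\mathrm{Hom}(x,x^\perp),\qquad E^{1}=\mathrm{Hom}(x^\perp,x).$$
Here $E^{-1}$ is the holomorphic tangent bundle $T$. The bundle $E^0$ consists of block diagonal matrices, and the adjoint action identifies it with $\mathrm{End}(T)$.

The flat differential is $d=\nabla+\theta+\theta^*$. The connection $\nabla$ is unitary and preserves the splitting. The $(1,0)$-form $\theta$ is given by $\theta(X)=\mathrm{ad}\,X$, and maps $E^j$ to $E^{j-1}$. This makes $E$ a polarized real variation of Hodge structure of weight $0$. We need three standard facts. All norms of forms are $L^2$ norms.

*Weil's estimate* ([W1], [MM], [R]). There is $C=C(n)$ such that every compactly supported $E$-valued $1$-form on $M$ satisfies
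$$\|\beta\|^2\le C\big(\|d\beta\|^2+\|d^*\beta\|^2\big).\tag{1}$$

*The Kähler identity* [Si, §2]. For a harmonic bundle on a Kähler manifold, the Laplacian of the flat connection is twice the Laplacian of the Higgs operator $\bar\partial+\theta$.

*Deligne's Hodge decomposition* [Z, §2]. Let $F$ be a compact Kähler manifold, and pull $E$ back by an equivariant holomorphic map $\widetilde F\to\mathbf B$. Then $H^1(F,E)=\bigoplus_p H^{p,1-p}$, and $H^{p,q}$ is conjugate to $H^{q,p}$. The space $H^{p,1-p}$ is the first hypercohomology group of the complex of holomorphic bundles
$$E^p\xrightarrow{\ \theta\ }\Omega^1_F\otimes E^{p-1}\xrightarrow{\ \theta\ }\Omega^2_F\otimes E^{p-2}\longrightarrow\cdots.\tag{2}$$

**2.4. Fibrations.** A *fibration* of $M$ is a proper surjective holomorphic map $f:M\to Y$ with connected fibers, where $Y$ is a complex manifold and $0<\dim Y<n$. The regular fibers fill up the complement $M^\circ$ of a proper analytic subset, and $f$ is a smooth fiber bundle on $M^\circ$.

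The *fiber group* $N$ is the image in $\Gamma$ of the fundamental group of a regular fiber. It is finitely generated. It is normal, because $\pi_1M^\circ\to\Gamma$ is onto. It is infinite, because $\Gamma$ is torsion free and a fiber cannot lift to $\mathbf B$.

**Theorem** [NR2, Theorems 0.1 and 0.4]. *A thick manifold $M$ has a fibration over a Riemann surface in either of the following cases.*

1. *There is a compact set whose complement has only unbounded components $M_1,\dots,M_m$, and $\sum_j[\Gamma:\mathrm{im}\,\pi_1M_j]\ge3$.*
2. *$M$ has at least two ends and $\Gamma$ is not finitely generated.*

This holds for complete Kähler manifolds of bounded geometry. We have applied Stein factorization to make the fibers connected.

## 3. Narrow manifolds

**3.1. Basic definitions.** Say that $M$ is *$(\varepsilon,D)$-narrow* if its injectivity radius is at least $\varepsilon$, and every point is within $D$ of a fixed minimizing line $\ell:\mathbf R\to M$. A manifold is narrow for some constants exactly when it is thick and quasi-isometric to $\mathbf R$.

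Fix $\varepsilon$ and $D$. Let $\mathcal K$ be the set of groups whose quotients are $(\varepsilon,D)$-narrow. Distances in the quotient vary continuously under geometric limits, so $\mathcal K$ is compact. It is also invariant under conjugation. In this section $C$ denotes various constants depending only on $n,\varepsilon,D$.

Let $b(x)=\lim_{s\to\infty}\big(\mathrm{dist}(x,\ell(-s))-s\big)$. This function is $1$-Lipschitz, $b(\ell(t))=t$, and every $x$ is within $2D$ of $\ell(b(x))$. Hence the slabs $\{t\le b\le t+1\}$ have diameter and volume at most $C$. For $r\ge1$, each ball of radius $r$ has volume between $r/C$ and $Cr$.

In particular, the injectivity radius of $M$ is bounded above. It follows that the limit set of $\Gamma$ is the whole sphere.

**3.2. The height function.**

**Lemma 3.1.** *An $(\varepsilon,D)$-narrow manifold has a pluriharmonic function $u$ such that*
$$|du|\le C;\qquad |u(x)-u(y)|\ge \mathrm{dist}(x,y)/C-C.\tag{3}$$
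*Every harmonic function with bounded gradient is a linear combination of $1$ and $u$.*

*Proof.* Let $\mu_s$ be a smooth bump function of fixed shape and integral $1$, supported within $\varepsilon/2$ of $\ell(s)$. By the Poincaré inequality and the Riesz theorem, there is a function $u_s$ of finite energy such that
$$\int\langle du_s,dh\rangle=\int(\mu_s-\mu_{-s})h$$
for all $h$ of finite energy. Taking $h$ to be a truncation of $u_s$ gives
$$\int_{\{a<u_s<a'\}}|du_s|^2\le a'-a.\tag{4}$$

Let $m=\sup|du_s|$, which is finite by interior elliptic estimates. By (4), the energy of $u_s$ on any $\varepsilon$-ball is at most $2\varepsilon m$. The interior estimates now give $m\le C(\sqrt m+1)$, and so $m\le C$. After adding constants and taking a subsequence, $u_s$ converges as $s\to\infty$ to a harmonic function $u$. This function satisfies (4) and $|du|\le C$.

Let $h_t=\min(1,\max(0,b-t))$. For any harmonic function $v$, the *flux* $\int\langle dv,dh_t\rangle$ is independent of $t$. By construction $u$ has flux $1$. Hence $u$ has energy at least $1/C$ on each unit slab.

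By the maximum principle, the values of $u$ on $\{s\le b\le t\}$ lie within $C$ of the interval between $u(\ell(s))$ and $u(\ell(t))$. So (4) gives
$$(t-s-1)/C\le|u(\ell(t))-u(\ell(s))|+C.$$
This proves (3).

Next we use the argument of [Gr] and [L]. Since $u$ is harmonic, $(dd^cu)^2\wedge\omega^{n-2}$ is a fixed negative multiple of $|dd^cu|^2\omega^n$. By Stokes' theorem and the Cauchy–Schwarz inequality,
$$\int\chi^2|dd^cu|^2\le C\int|d\chi|^2|du|^2$$
for compactly supported $\chi$. If $\chi$ is a fixed cutoff function of $b/s$, the right side is $O(1/s)$. Hence $dd^cu=0$.

Finally, let $v$ be harmonic with bounded gradient. Subtracting a multiple of $u$, we arrange that $v$ has flux $0$. Integration by parts gives
$$\int(h_{-t}-h_t)|dv|^2=\int\big(v-v(\ell(t))\big)\langle dv,dh_t\rangle-\int\big(v-v(\ell(-t))\big)\langle dv,dh_{-t}\rangle .$$
The right side is bounded, so $v$ has finite energy. Hence $|dv|\to0$ at infinity. But then the right side tends to $0$, and $v$ is constant. ∎

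We normalize so that $u(\ell(0))=0$ and $u(\ell(t))\to\pm\infty$ as $t\to\pm\infty$.

**3.3. The core group.** Say that a narrow manifold is *fibered* if it has a fibration over a Riemann surface. Define the *core group* $N$ to be the fiber group of such a fibration if there is one, and to be $\Gamma$ otherwise. For $x\in\mathbf B$, let
$$S(x,R)=\{\gamma\in\Gamma:\ \mathrm{dist}(x,\gamma x)\le R\}.$$

**Lemma 3.2.** *The core group is finitely generated and normal, and fixes no nonzero vector of $\mathfrak g$. There is $R_0=R_0(n,\varepsilon,D)$ such that, for every $x$, the group generated by $S(x,R_0)$ contains $N$.*

*Proof.* Let $\bar x$ be the image of $x$ in $M$, and let $t=u(\bar x)$. By (3), the set $W=\{|u-t|<1\}$ lies in a ball of radius $C$ about $\bar x$. The image of the fundamental group of this ball lies in the group generated by $S(x,2C+1)$. We will show that this image contains $N$.

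If $M$ is fibered, then $u$ is constant on each fiber. Thus $W$ contains a regular fiber, and we are done.

Suppose $M$ is not fibered. By the maximum principle, the sets $\{u>a\}$ and $\{u<a\}$ have no bounded components. By (3), each has just one unbounded component. By the theorem in §2.4, their fundamental groups both map onto $\Gamma$.

Thus the preimages in $\mathbf B$ of $\{u>t-1\}$ and $\{u<t+1\}$ are connected. These two open sets cover $\mathbf B$, and $H_1(\mathbf B)=0$. By Mayer–Vietoris, their intersection is connected. That is, $\pi_1W$ maps onto $\Gamma$. In particular, $\Gamma$ is finitely generated.

In both cases $N$ is infinite and normal, so it has trivial centralizer by §2.1. ∎

**3.4. The foliation.** Lift $u$ to $\mathbf B$ and let $\alpha=\partial u$. This is a nonzero closed holomorphic $1$-form. Define
$$\Lambda(\Gamma)=\{g\in G:\ g^*\alpha\wedge\alpha=0\}.$$
This is the stabilizer of the singular foliation $\mathcal F(\Gamma)=\ker\alpha$.

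**Lemma 3.3.** *$\Lambda(\Gamma)$ is a discrete group containing $\Gamma$.*

*Proof.* It is a closed subgroup containing $\Gamma$. Since $\Gamma$ is Zariski dense, its Lie algebra is $0$ or $\mathfrak g$. The second case is impossible, because the stabilizer of a point of $\mathbf B$ preserves no complex hyperplane in the tangent space. ∎

**Lemma 3.4.** *Let $v$ be a real pluriharmonic function on $\mathbf B$ with bounded gradient. If $v$ is invariant under a finite index subgroup of $N$, then $\partial v\wedge\alpha=0$.*

*Proof.* If $M$ is fibered, then $u$ and $v$ descend to a finite cover of each regular fiber, and are constant there. The result follows.

Otherwise $v$ descends to a finite cover of $M$. By the proof of Lemma 3.2, every ball of radius $C$ in $M$ has connected preimage in this cover. So the covering map is a quasi-isometry, and the cover is narrow. Now apply the last statement of Lemma 3.1 to the cover. ∎

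## 4. The vanishing lemma

In this section we show that $H^1(\Gamma,\mathfrak g)=0$ for all $\Gamma\in\mathcal K$.

**4.1. Growth of cocycles.**

**Lemma 4.1.** *Every class in $H^1(\Gamma,\mathfrak g)$ is represented by a closed $E$-valued $1$-form $\nu$ with $|\nu|\le Ae^{A|u|}$, for some constant $A$.*

*Proof.* Fix $R\ge\max(R_0,4D+6)$. For a cocycle $c$, define
$$\|c\|_{x,r}=\max\{|c(\gamma)|_x:\ \gamma\in S(x,r)\}.$$
We claim there is a constant $C$ such that
$$\|c\|_{x,R+3}\le C\|c\|_{x,R+1}\tag{5}$$
for all $\Gamma\in\mathcal K$, all $c$, and all $x$. By conjugation, it suffices to treat $x=o$.

If the claim fails, there are $\Gamma_k\in\mathcal K$, cocycles $c_k$ with $\|c_k\|_{o,R+1}\le1$, and a bounded sequence $\gamma_k\in\Gamma_k$ with $|c_k(\gamma_k)|_o\to\infty$. We may assume that $\Gamma_k\to\Gamma'\in\mathcal K$ and $\gamma_k\to\gamma$.

Let $p_1,\dots,p_m$ generate the core group $N'$ of $\Gamma'$, and let $q_i=\gamma p_i\gamma^{-1}$. By Lemma 3.2, each $p_i$ and each $q_i$ is a word in elements of $\Gamma'$ moving $o$ at most $R$. Replace the letters by approximants in $\Gamma_k$, which move $o$ at most $R+1$. This gives elements $p_{ik}$ and $q_{ik}$ on which $c_k$ is bounded. For large $k$ we have $q_{ik}=\gamma_kp_{ik}\gamma_k^{-1}$. The cocycle identity gives
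$$(1-q_{ik})\,c_k(\gamma_k)=c_k(q_{ik})-\gamma_k\,c_k(p_{ik}).$$
The right side is bounded. Normalizing $c_k(\gamma_k)$ and taking a limit, we get a unit vector fixed by all the $q_i$. The $q_i$ generate $N'$, so this contradicts Lemma 3.2. This proves (5).

Lift $\ell$ to $\mathbf B$ and let $x_j$ be the lift of $\ell(j)$, for $j\in\mathbf Z$. We have $S(x_{j\pm1},R+1)\subset S(x_j,R+3)$, and the norms at neighboring points are uniformly comparable. So (5) shows that $\|c\|_{x_j,R+1}$ grows at most exponentially in $|j|$.

The balls of radius $D+1$ about the points $\gamma x_i$ cover $\mathbf B$. The concentric balls of radius $D+2$ have bounded overlap. Choose an equivariant partition of unity $\psi_{i,\gamma}$ subordinate to the larger balls, with bounded gradients. Let
$$\sigma=\sum_{i,\gamma}\psi_{i,\gamma}\,c(\gamma).$$
Then $\sigma(\gamma y)=\gamma\sigma(y)+c(\gamma)$, so $\nu=d\sigma$ descends to $M$ and represents $c$.

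If $\psi_{i,\gamma}$ is nonzero somewhere within $D+1$ of $x_j$, then $|i-j|\le2D+3$ and $\gamma\in S(x_j,4D+6)$. Thus $|\nu|\le C\|c\|_{x_j,R+1}$ on that ball. The lemma now follows from (3). ∎

**4.2. Linear weights.** For $t\in\mathbf R$, let $d_t=d+t\,du\wedge$.

**Lemma 4.2 (the rescaling lemma).** *For every $\tau$ there is a constant $C_\tau$ such that*
$$\|\beta\|^2\le C_\tau\big(\|d_t\beta\|^2+\|d_t^*\beta\|^2\big)\tag{6}$$
*for all $|t|\le\tau$ and all compactly supported $E$-valued $1$-forms $\beta$.*

*Proof.* Since $|du|$ is bounded, (1) implies (6) for $|t|\le t_0$, where $t_0>0$ is small.

Since $u$ is pluriharmonic, the flat connection $d_t$ and the given metric make $E$ a harmonic bundle. Its Higgs operator is
$$P_t=\nabla^{0,1}+\theta+t\,\partial u\wedge .$$
By the Kähler identity, (6) is equivalent to the same inequality for $P_t$, up to a factor of $2$.

Since $M$ is complete, compactly supported forms are dense in the relevant graph norms. So the inequality for $P_t$, with constant $C^2$, is equivalent to the following two properties of its $L^2$ complex. (See [Hö, §1.1].)

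1. Every closed $1$-form $\beta$ has a primitive of norm at most $C\|\beta\|$.
2. Every exact $2$-form $\eta$ has a primitive of norm at most $C\|\eta\|$.

These properties do not mention adjoints. They are preserved by a bounded isomorphism $Q$ of complexes, with $C$ replaced by $C\|Q\|\|Q^{-1}\|$.

For $\lambda\ne0$, let $Q_\lambda$ multiply the $(p,q)$-forms with values in $E^j$ by $\lambda^{p+j}$. The operators $\nabla^{0,1}$ and $\theta$ preserve $p+j$, and $\partial u\wedge$ raises it by $1$. Therefore
$$Q_\lambda P_{t_0}Q_\lambda^{-1}=P_{\lambda t_0}.$$
The operators $Q_\lambda^{\pm1}$ are uniformly bounded for $1\le|\lambda|\le\tau/t_0$. This gives (6) for $t_0\le|t|\le\tau$. ∎

**4.3. Bending the weight.**

**Lemma 4.3 (the vanishing lemma).** *If $\Gamma\in\mathcal K$ then $H^1(\Gamma,\mathfrak g)=0$.*

*Proof.* Let $\nu$ and $A$ be as in Lemma 4.1. Fix $\tau>A$. For a large number $r$, define
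$$w(s)=\tau\sqrt{s^2+r^4};\qquad d_w=d+w'(u)\,du\wedge .$$
We have $|w'|\le\tau$ and $|w''|\le\tau/r^2$.

Choose functions $\chi_i$ of $u$ with $\sum\chi_i^2=1$ and $|d\chi_i|=O(1/r)$, supported over intervals of length $r$ which have bounded overlap. Let $t_i$ be a value of $w'$ on the $i$th interval. On the support of $\chi_i$,
$$d_{t_i}(\chi_i\beta)=\chi_i\,d_w\beta+O(1/r)|\beta|,$$
and likewise for the adjoints. The implied constants do not depend on $r$. Applying (6) to each $\chi_i\beta$ and summing, we get
$$\|\beta\|^2\le 2C_\tau\big(\|d_w\beta\|^2+\|d_w^*\beta\|^2\big)+O(1/r^2)\|\beta\|^2 .$$
For large $r$ the last term can be absorbed. Hence every $d_w$-closed $1$-form in $L^2$ is $d_w$-exact.

The form $e^{-w(u)}\nu$ is $d_w$-closed. It lies in $L^2$, because $\tau>A$ and the sets $\{s\le u\le s+1\}$ have bounded volume. So $e^{-w(u)}\nu=d_w\sigma$ for some section $\sigma$. This says that $\nu=d(e^{w(u)}\sigma)$. ∎

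**Corollary 4.4.** *If $\Gamma\in\mathcal K$, then every finite subset of $\Gamma$ lies in a finitely generated group $H$ with $N\subset H\subset\Gamma$ and $H^1(H,\mathfrak g)=0$.*

*Proof.* Since $N$ fixes no nonzero vector, the inflation-restriction sequence gives $H^1(H,\mathfrak g)=H^1(N,\mathfrak g)^H$ whenever $N\subset H\subset\Gamma$. The space $H^1(N,\mathfrak g)$ is finite dimensional. By Lemma 4.3, $\Gamma$ fixes no nonzero vector in it. Hence finitely many elements of $\Gamma$ already have no common nonzero fixed vector. Let $H$ be generated by these, by $N$, and by the given finite set. ∎

## 5. The covering proof: Narrow case

**5.1. Stability.**

**Lemma 5.1 (the stability lemma).** *Let $\Gamma\in\mathcal K$, and let $\Gamma_k$ be torsion free discrete groups converging to $\Gamma$. There are $g_k\to1$ such that, for large $k$,*
$$N\subset g_k\Gamma_kg_k^{-1}\subset\Lambda(\Gamma).$$

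*Proof.* Let $M_k=\Gamma_k\backslash\mathbf B$. There are two cases.

*Case 1: $M$ is not fibered.* Here $\Gamma=N$ is finitely generated. By Lemmas 2.1 and 4.3, we may conjugate so that $\Gamma\subset\Gamma_k$. Then $M$ covers $M_k$. The points of $M$ over the base point $o_k\in M_k$ correspond to the cosets in $\Gamma\backslash\Gamma_k$.

Fix $r\ge1$. By considering translates of a Dirichlet domain, we see that the number of these points in a ball $B_M(y,r)$ is at most
$$\frac{\mathrm{vol}\,B_M(y,2r)}{\mathrm{vol}\,B_{M_k}(o_k,r)}.$$
The denominator converges to the volume of an $r$-ball in $M$. By §3.1, for large $k$ the ratio is at most an integer $m$ which is independent of $r$ and $y$. Take $r=mR_0$.

The group $\Gamma$ acts on $\Gamma\backslash\Gamma_k$ from the right. Its generators in $S(o,R_0)$ move the corresponding points of $M$ by at most $R_0$. An orbit with more than $m$ points would have $m+1$ points within $m$ steps of one of them. This is impossible, so all orbits are finite.

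In other words, $\Gamma\cap\gamma^{-1}\Gamma\gamma$ has finite index in $\Gamma$ for every $\gamma\in\Gamma_k$. This subgroup preserves $u\circ\gamma$. By Lemma 3.4, $\gamma\in\Lambda(\Gamma)$.

*Case 2: $M$ has a fibration $f$ over a Riemann surface.* Let $U$ be the preimage of a small closed disk of regular values. Fix a lift of $U$ to $N\backslash\mathbf B$, and a compact set $K\subset\mathbf B$ projecting onto this lift. By Corollary 4.4 and Lemma 2.1, we may conjugate so that $\Gamma_k$ contains $N$, and also contains every $\gamma\in\Gamma$ with $\gamma K\cap K\ne\emptyset$.

We claim that $U\to N\backslash\mathbf B\to M_k$ is injective for large $k$. Suppose that $\gamma_k\in\Gamma_k$ and $\gamma_kK\cap K\ne\emptyset$. On a subsequence, $\gamma_k$ converges to some $\gamma\in\Gamma$ with $\gamma K\cap K\neq\emptyset$. Then $\gamma\in\Gamma_k$, and so $\gamma_k=\gamma$ eventually, by §2.2. Thus, for large $k$, points of $K$ which are identified in $M_k$ are already identified in $M$. This proves the claim.

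Let $\eta$ be the pullback to $U$ of a nonzero nonnegative area form supported in the interior of the disk. Extend $\eta$ by zero to $M_k$. It is a closed semipositive $(1,1)$-form. Now pull it back to $N\backslash\mathbf B$.

The preimage of $M^\circ$ in $N\backslash\mathbf B$ is connected, and is a fiber bundle whose fibers are the lifts $F$ of the regular fibers. Hence
$$\int_F\eta\wedge\omega^{n-2}$$
is independent of $F$. It vanishes for the fibers in the chosen lift of $U$. By semipositivity, the tangent spaces to every $F$ lie in the kernel of $\eta$.

Lift $\eta$ to $\mathbf B$, where it is $\Gamma_k$-invariant. On the nonempty open set $\{\eta\neq0\}$, its kernel agrees with $\ker\alpha$ off a proper analytic subset. So $\gamma^*\alpha\wedge\alpha$ vanishes on an open set for each $\gamma\in\Gamma_k$. Being holomorphic, it vanishes everywhere. ∎

**5.2. The lattice.**

**Lemma 5.2.** *If $\Gamma\in\mathcal K$ then $\Lambda(\Gamma)$ is a cocompact lattice.*

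*Proof.* Write $\Lambda=\Lambda(\Gamma)$, which is discrete by Lemma 3.3. Let $h_k$ be any sequence in $G$. On a subsequence, $h_k^{-1}\Gamma h_k$ converges to some $\Gamma'\in\mathcal K$. By Lemma 5.1 there are $g_k\to1$ such that, with $a_k=h_kg_k^{-1}$, the group $a_k^{-1}\Gamma a_k$ contains the core group of $\Gamma'$.

The function $u\circ a_k$ is invariant under that core group. By Lemma 3.4, $a_k$ carries $\mathcal F(\Gamma')$ to $\mathcal F(\Gamma)$. Hence the coset $\Lambda a_k$ is independent of $k$, for large $k$. Therefore $\Lambda h_k=\Lambda a_kg_k$ converges. This shows that $\Lambda\backslash G$ is compact. ∎

**5.3. Proof of the Tube Theorem.** By Lemma 5.1, each $\Gamma\in\mathcal K$ has an open neighborhood in which every torsion free discrete group is conjugate into $\Lambda(\Gamma)$. Finitely many of these neighborhoods cover $\mathcal K$. Let $\mathcal U$ be their union. By Lemma 5.2, the corresponding groups $\Lambda(\Gamma)$ are cocompact lattices.

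Consider manifolds $\Gamma_k\backslash\mathbf B$ containing $(\varepsilon,D)$-tubes whose radii tend to $\infty$. Conjugate so that $o$ lies over the midpoint of the tube. On a subsequence, the groups converge and the tubes converge to a minimizing line. The limit group belongs to $\mathcal K$. Hence every group with a sufficiently long tube has a conjugate in $\mathcal U$. ∎

**5.4. Proof of Statement 1.** Suppose an end has injectivity radius at least $\varepsilon$ and lies within $D$ of a minimizing ray. Given $L$, any segment of length $2L$ sufficiently far along the ray is an $(\varepsilon,2D)$-tube of radius $L$. Now apply the Tube Theorem. ∎

## 6. Rigid fibers

**6.1. Hodge types.**

**Lemma 6.1 (the fiber lemma).** *Let $F$ be a connected compact Kähler manifold. Let $\phi:\widetilde F\to\mathbf B$ be a holomorphic map, equivariant for a representation $\pi_1F\to G$, whose rank is at least $2$ somewhere.*

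1. *$H^1(F,\phi^*T)=0$.*
2. *If $\phi$ is an immersion whose normal bundle is holomorphically trivial over $F$, then $H^1(\pi_1F,\mathfrak g)=0$.*

*Proof.* We use the complex (2). Only $p=-1,0,1,2$ can contribute to $H^1$.

For $p=2$ the first term is zero. So an element of $H^{2,-1}$ is a holomorphic $E^1$-valued $1$-form $\sigma$ such that
$$[d\phi(X),\sigma(Y)]=[d\phi(Y),\sigma(X)]$$
for all tangent vectors $X,Y$. The block of this equation in $\mathrm{End}(x^\perp)$ reads
$$d\phi(X)\circ\sigma(Y)=d\phi(Y)\circ\sigma(X).$$
If $d\phi(X)$ and $d\phi(Y)$ are independent, the two sides have images in different lines, and so $\sigma(X)=\sigma(Y)=0$. Such pairs are dense. Hence $H^{2,-1}=0$.

By conjugation, $H^{-1,2}=0$. For $p=-1$ the complex consists of the single bundle $\phi^*T$. This proves Statement 1.

For $p=0$ the complex is, up to sign, the restriction map
$$\mathrm{End}(\phi^*T)\longrightarrow\mathrm{Hom}(T_F,\phi^*T).$$
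Under the hypothesis of Statement 2, this map is onto. Its kernel is the bundle of homomorphisms from the normal bundle to $\phi^*T$, which is a sum of copies of $\phi^*T$. By Statement 1, $H^{0,1}=0$. By conjugation, $H^{1,0}=0$. ∎

**6.2. The normalizer.** From now on, $f:M\to Y$ is as in the Fibration Theorem, $F$ is a regular fiber, and $N$ is the fiber group. Let $\rho:\pi_1F\to N$ be the natural map. Let $\Lambda$ be the normalizer of $N$ in $G$. We know that $\Gamma\subset\Lambda$. Since $F$ has trivial normal bundle and $\dim F\ge2$, Lemma 6.1 gives $H^1(\pi_1F,\mathfrak g)=0$.

**Lemma 6.2.** *$N$ fixes no point at infinity and has trivial centralizer. The group $\Lambda$ is discrete.*

*Proof.* Suppose $N$ preserves a proper complete totally geodesic submanifold $Z\subset\mathbf B$. The squared distance to $Z$ descends to $N\backslash\mathbf B$. By §2.1 it cannot have a positive maximum on a lifted regular fiber. These fibers are dense in $N\backslash\mathbf B$, so we have a contradiction. Similarly, $N$ preserves no Busemann function.

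A discrete group fixing a point at infinity preserves a geodesic or a Busemann function. So $N$ fixes no such point.

If $g\ne1$ centralizes $N$, then $N$ preserves the fixed set of $g$ in $\mathbf B$, the axis of $g$, or the fixed point of $g$ at infinity, according to the type of $g$. We have excluded all three.

Finally, $\Lambda$ is closed, and its identity component centralizes the discrete group $N$. ∎

**Lemma 6.3.** *A finitely generated group $\Pi$ has only finitely many conjugacy classes of representations into $G$ with $H^1(\Pi,\mathfrak g)=0$.*

*Proof.* These representations form a semialgebraic set, which has finitely many components. By [W2], each of their conjugacy classes is open in $\mathrm{Hom}(\Pi,G)$. So each component lies in a single class. ∎

## 7. The covering proof: Fibered case

**7.1. An algebraic family.**

**Lemma 7.1.** *There are a smooth connected quasiprojective variety $X$, a homomorphism $\pi_1X\to\Lambda$, and an equivariant holomorphic map $\Phi:\widetilde X\to\mathbf B$ which has rank $n$ somewhere.*

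*Proof.* The canonical bundle of $M$ is positive. Over a small ball $\Delta\subset Y$ of regular values, one of its powers embeds the fibers in a fixed projective space. This gives a holomorphic map from $\Delta$ to a Hilbert scheme.

The Zariski closure of the image is irreducible. Let $V$ be a smooth nonempty Zariski open subset of it, over which the universal family $X\to V$ is smooth with connected fibers. Replacing $\Delta$ by a smaller ball, we may assume that $\Delta$ maps into $V$. We take $F$ to be a fiber over $\Delta$.

First we extend $\rho$. Let $\Pi$ be the image of $\pi_1F$ in $\pi_1X$. It is normal, with quotient $\pi_1V$. The kernel of $\pi_1F\to\Pi$ comes from $\pi_2V$, and so is central. Since $N$ has trivial center, $\rho$ descends to $\Pi$. We still have $H^1(\Pi,\mathfrak g)=0$.

By Lemma 6.3, the conjugacy class of $\rho$ has finite orbit under $\pi_1V$. Replacing $V$ by a finite cover, we may assume it is fixed. For each $\delta\in\pi_1X$ there is then an element $\hat\rho(\delta)\in G$ such that
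$$\rho(\delta\gamma\delta^{-1})=\hat\rho(\delta)\rho(\gamma)\hat\rho(\delta)^{-1};\qquad\gamma\in\Pi .$$
It is unique by Lemma 6.2. Hence $\hat\rho:\pi_1X\to\Lambda$ is a homomorphism extending $\rho$.

Let $\mathcal B\to X$ be the associated flat bundle with fiber $\mathbf B$. Say that $v\in V$ is *good* if $\mathcal B$ has a holomorphic section $\phi_v$ over the fiber $X_v$. The points coming from $\Delta$ are good. We will show that all points are good, and that the sections fit together.

*Rank.* Let $\kappa$ be the Fubini–Study form. The integral
$$\int_{X_v}\phi_v^*\omega^2\wedge\kappa^{\dim F-2}$$
depends only on cohomology classes defined on all of $X$. So it has the same positive value for all good $v$. Thus $\phi_v$ has rank at least $2$ somewhere.

*Uniqueness.* The squared distance between two holomorphic sections over $X_v$ is plurisubharmonic, hence constant. In negative curvature, a positive constant would force real rank at most $1$, by Hartman's argument [H]. So $\phi_v$ is unique.

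*Openness.* The graph of $\phi_v$ is a compact submanifold of $\mathcal B|X_v$, with normal bundle $\phi_v^*T$. Kodaira's stability theorem [Ko] says that a compact submanifold of one fiber of a holomorphic submersion extends to a holomorphic family of submanifolds in the nearby fibers, provided that $H^1$ of its normal bundle in the fiber vanishes. Lemma 6.1 gives the vanishing. The nearby submanifolds are again graphs. So the good set is open, and $\phi_v$ depends holomorphically on $v$.

*Closedness.* Let good points $v_k$ converge to $v$. By the Schwarz lemma, the equivariant maps $\phi_{v_k}$ are uniformly Lipschitz. So the generators of $N$ move the image of a base point a bounded distance. Since $N$ fixes no point at infinity, these images stay in a compact set. By Montel's theorem, a subsequence converges to a holomorphic section over $X_v$.

Thus every $v$ is good, and we get a holomorphic section of $\mathcal B$. This is the map $\Phi$. Its pullback to the family over $\Delta$ is the developing map of the open set $f^{-1}(\Delta)\subset M$. So $\Phi$ has rank $n$ somewhere. ∎

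**7.2. Finite volume.**

**Lemma 7.2.** *$\Lambda$ is a lattice.*

*Proof.* Choose a point where $\Phi$ has rank $n$. Replace $X$ by the smooth locus of an irreducible $n$-dimensional subvariety through this point, transverse to $\ker d\Phi$. Choose a smooth compactification $\overline X$ whose boundary has simple normal crossings. Let $X^+$ be the complement in $\overline X$ of those boundary components around which the monodromy has infinite order.

The map $\Phi:X\to\Lambda\backslash\mathbf B$ extends holomorphically to $X^+$. Indeed, near an added point the monodromy becomes trivial on a finite branched cover of a polydisk. There $\Phi$ lifts to a bounded holomorphic map, which extends by Riemann's theorem. The extension takes values in $\mathbf B$ by the maximum principle.

The extension is proper. Otherwise, there are points $y_k\in X$ approaching a deleted component, such that $\Phi(y_k)$ converges. The small loop through $y_k$ around this component has Poincaré length tending to $0$. By the Schwarz lemma, conjugates in $\Lambda$ of its monodromy move a convergent sequence in $\mathbf B$ by amounts tending to $0$. Since $\Lambda$ is discrete, the monodromy has finite order. This is a contradiction.

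By Remmert's theorem, $\Phi(X^+)$ is an analytic subset of $\Lambda\backslash\mathbf B$. It has interior, so it is everything. Hence the volume of $\Lambda\backslash\mathbf B$ is at most a constant times $\int_X\Phi^*\omega^n$. This integral is finite. To see this, cover $\overline X$ by finitely many small polydisks, and use the Schwarz lemma to bound the integrand by the Poincaré volume form. ∎

**7.3. Proof of the Fibration Theorem.** Two statements remain.

Suppose that $M$ is thick. The regular fibers are connected and all have the same volume. By Lelong's inequality, a fiber has a definite amount of volume in each ball of small fixed radius centered on it. So the fibers have bounded diameter. If $\Lambda\backslash\mathbf B$ had a cusp, some regular fiber would map entirely into the cusp. This is impossible, because the cusp carries a strictly plurisubharmonic Busemann function. So $\Lambda$ is cocompact.

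For finiteness, note that $K_F=K_M|F$. Thus $K_F$ is ample, and its top self-intersection is a fixed multiple of the volume of $F$. Manifolds of a given dimension with ample canonical bundle of bounded self-intersection form finitely many deformation types, by Matsusaka's theorem and [KM]. So there are finitely many possibilities for $\pi_1F$. By Lemmas 6.1 and 6.3, there are finitely many possibilities for the conjugacy class of $N$. Finally, $N$ determines $\Lambda$. ∎

**7.4. Proof of Statements 2 and 3.** By the theorem in §2.4, $M$ has a fibration over a Riemann surface. Since $n\ge3$, the Fibration Theorem applies. Since $M$ is thick, $\Gamma$ lies in a cocompact lattice. This completes the proof of the Main Theorem. ∎

## References

[ABB] M. Abert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, and I. Samet, On the growth of $L^2$-invariants of locally symmetric spaces, II: Exotic invariant random subgroups in rank one, arXiv:1612.09510.

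[A] D. Arapura, Higgs line bundles, Green–Lazarsfeld sets, and maps of Kähler manifolds to curves, *Bull. Amer. Math. Soc.* **26** (1992).

[BS] I. Biringer and J. Souto, A finiteness theorem for hyperbolic 3-manifolds, *J. London Math. Soc.* **84** (2011).

[C] R. Canary, A covering theorem for hyperbolic 3-manifolds and its applications, *Topology* **35** (1996).

[DG] T. Delzant and M. Gromov, Cuts in Kähler groups, *Progr. Math.* **248** (2005).

[D] M. Deraux, Forgetful maps between Deligne–Mostow ball quotients, *Geom. Dedicata* **150** (2011).

[Gri] P. Griffiths, Periods of integrals on algebraic manifolds, III, *Publ. Math. IHÉS* **38** (1970).

[Gr] M. Gromov, Sur le groupe fondamental d'une variété kählérienne, *C. R. Acad. Sci. Paris* **308** (1989).

[H] P. Hartman, On homotopic harmonic maps, *Canad. J. Math.* **19** (1967).

[Hö] L. Hörmander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, *Acta Math.* **113** (1965).

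[Kap] M. Kapovich, Lectures on complex hyperbolic Kleinian groups, arXiv:1911.12806.

[Kaz] D. Kazhdan, Some applications of the Weil representation, *J. Analyse Math.* **32** (1977).

[Kl] B. Klingler, Local rigidity for complex hyperbolic lattices and Hodge theory, *Invent. Math.* **184** (2011).

[Ko] K. Kodaira, On stability of compact submanifolds of complex manifolds, *Amer. J. Math.* **85** (1963).

[KM] J. Kollár and T. Matsusaka, Riemann–Roch type inequalities, *Amer. J. Math.* **105** (1983).

[KoM] V. Koziarz and N. Mok, Nonexistence of holomorphic submersions between complex unit balls equivariant with respect to a lattice and their generalizations, arXiv:0804.2122.

[L] P. Li, On the structure of complete Kähler manifolds with nonnegative curvature near infinity, *Invent. Math.* **99** (1990).

[MM] Y. Matsushima and S. Murakami, On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds, *Ann. of Math.* **78** (1963).

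[NR1] T. Napier and M. Ramachandran, Structure theorems for complete Kähler manifolds and applications to Lefschetz type theorems, *Geom. Funct. Anal.* **5** (1995).

[NR2] T. Napier and M. Ramachandran, Filtered ends, proper holomorphic mappings of Kähler manifolds to Riemann surfaces, and Kähler groups, *Geom. Funct. Anal.* **17** (2008); arXiv:math/0506254.

[R] M. S. Raghunathan, On the first cohomology of discrete subgroups of semisimple Lie groups, *Amer. J. Math.* **87** (1965).

[S] R. E. Schwartz, Ideal triangle groups, dented tori, and numerical analysis, *Ann. of Math.* **153** (2001).

[Si] C. Simpson, Higgs bundles and local systems, *Publ. Math. IHÉS* **75** (1992).

[W1] A. Weil, On discrete subgroups of Lie groups, II, *Ann. of Math.* **75** (1962).

[W2] A. Weil, Remarks on the cohomology of groups, *Ann. of Math.* **80** (1964).

[Z] S. Zucker, Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincaré metric, *Ann. of Math.* **109** (1979).
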